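\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathrm i}
\newcommand{\dd}{\mathsf d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Scattering at thresholds on manifolds with corners]{Scattering at thresholds on manifolds with corners and the accumulation of eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

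\begin{document}

\begin{abstract}
On a complete manifold with corners of codimension two, the resolvent of a compatible Laplacian has a convergent expansion in powers and logarithms at every real energy, thresholds included. We prove this without assumptions on the kernel at the corner or on threshold resonances, and we determine the group generated by the exponents. For the Hodge Laplacian at zero energy it is given by angles between subspaces in cohomology, and irrational exponents occur already for functions in dimension three. As a consequence, the eigenvalues have finite multiplicity and no finite accumulation point. The restriction on the codimension is sharp: in every higher codimension we construct a Laplace--Beltrami operator with infinitely many eigenvalues in a bounded interval.
\end{abstract}

\maketitle

\section{Introduction and main results}

Manifolds with corners lead to a geometric many-body problem in which several cylindrical ends interact. Let $X_0$ be a compact connected Riemannian manifold with corners of codimension two whose metric is a product near every face. Let $M$ be the disjoint union of its boundary hypersurfaces and $Y=\partial M$. Each point of the corner occurs twice in $Y$, and we let $\iota$ be the involution exchanging the two copies. Let $Z=M\cup_Y(\R^+\times Y)$, with coordinate $y$ on $\R^+$. The associated \emph{complete manifold with corners} is
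\[
X=\bigl(X_0\cup_M(\R^+\times Z)\bigr)/\sim,\qquad
(x,y,\eta)\sim(y,x,\iota\eta)\quad\text{on }\R^+\times\R^+\times Y .
\]
In higher codimension one attaches in the same way $(\R^+)^j\times F$ to every face $F$ of codimension $j$.

A \emph{compatible Laplacian} is a formally self-adjoint operator $\Delta$ of Laplace type on a Hermitian bundle over $X$ which respects this structure. That is, over $\R^+\times Z$ and $\R^+\times Y$ the bundle is pulled back from $Z$ and $Y$, and
\[
\Delta=-\partial_x^2+\Delta_Z,\qquad \Delta_Z=-\partial_y^2+\Delta_Y .
\]
The two pull-backs over the quadrant are identified by a unitary lift of $\iota$, which acts on sections over $Y$ as an involution commuting with $\Delta_Y$. Examples are the Laplacian on forms and the square of a Dirac operator of product type. The eigenvalues of $\Delta_Y$ and $\Delta_Z$ are called \emph{thresholds}.

If the corner is empty, $X$ has cylindrical ends. Then the resolvent has at most a square root branch point at a threshold \cite{Gu89,Me93}, and the eigenvalues form a discrete set \cite{Do84}. For forms, M\"uller and Strohmaier \cite{MS10} expressed the value and the derivative of the scattering matrix at zero in terms of cohomology. The corresponding program for corners goes back to Melrose \cite{Me95} and M\"uller \cite{Mu96}. M\"uller continued the resolvent to a neighborhood of zero under the hypothesis $\ker\Delta_Y=0$, which excludes the Laplacian on functions. Cano Garc\'{\i}a \cite{Ca11a,Ca11b} treated the energies away from the thresholds. He proved that the eigenvalues there have finite multiplicity and that they can accumulate only at thresholds, and he left open whether they do. Threshold expansions are known for Euclidean and conic ends \cite{GS13,JMS14,SW20,CD23}, where the model at infinity is solved by separation of variables. At a corner there is no such model, because the scattering matrices of adjacent hypersurfaces depend on the energy and do not commute.

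To state our results, call $\lambda^\gamma(\log\lambda)^l$, with $\gamma\in\R$ and $l\in\Z$, a \emph{monomial with exponent} $\gamma$. It is \emph{small} if it tends to zero with $\lambda$. A function with values in a Banach space is \emph{regular} if, for small $\lambda$, it equals $\Psi(m_1(\lambda),\dots,m_n(\lambda))$, where the $m_j$ are small monomials and $\Psi$ is holomorphic near $0\in\C^n$. It is \emph{admissible} if it is a monomial times a regular function. For every $\Theta>0$ an admissible function is holomorphic on a sector $0<|\lambda|<r_\Theta$, $|\arg\lambda|<\Theta$ of the logarithmic cover. There it is the sum of a unique absolutely convergent series of monomials (see Appendix \ref{app}).

Let $\tau\in\R$ and $V=\ker(\Delta_Y-\tau)$. For $v\in V$ and small $\lambda>0$, the operator $\Delta_Z$ has a generalized eigensection of energy $\tau+\lambda^2$ whose $V$-component on the cylinder is $e^{-\I\lambda y}v+e^{\I\lambda y}\widetilde S(\lambda)v$ and whose other components are outgoing or decaying. The limit $S_\tau=\widetilde S(0)$ is a self-adjoint involution of $V$ (Lemma \ref{cyl}). Let $\Gamma_\tau\subset\R$ be the group generated by $1$ and the numbers $2b$ for which $e^{2\pi\I b}$ is an eigenvalue of the unitary map $(\iota S_\tau)^4$.

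\begin{theorem}\label{main1}
Let $\Delta$ be a compatible Laplacian on a complete manifold with corners of codimension two. Let $\tau\in\R$ and $0\ne\rho\in C_c^\infty(X,\R)$, and put
\[
R(\lambda)=\rho(\Delta-\tau-\lambda^2)^{-1}\rho,\qquad 0<\arg\lambda<\pi/2 .
\]
\begin{enumerate}
\item[(i)] $R$ is admissible, with values in the bounded operators on $L^2$. It is the sum of a regular function and an admissible function of bounded finite rank.
\item[(ii)] The group generated by $1$ and the exponents in the expansion of $R$ is exactly $\Gamma_\tau$.
\end{enumerate}
\end{theorem}

In particular, the resolvent can be continued around $\tau$ any number of times, and its poles do not accumulate at $\tau$ on any of these sheets. The theorem also settles the question on the point spectrum.

\begin{theorem}\label{main2}
In codimension two, every bounded interval contains only finitely many eigenvalues of a compatible Laplacian, counted with multiplicity.
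\end{theorem}

For forms at zero energy the exponents have a cohomological description. Identify $H^j_{dR}(Y)$ with the harmonic forms, and let $L^j$ be the image of $H^j_{dR}(M)\to H^j_{dR}(Y)$. Let $\mathsf T_j\colon L^j\to L^j$ be $\iota^*$ followed by the orthogonal projection onto $L^j$. It is a self-adjoint contraction.

\begin{theorem}\label{main3}
If $X_0$ is oriented and $\Delta$ is the Laplacian on $j$-forms, then $\Gamma_0$ is generated by $1$ and the numbers
\[
\frac4\pi\arccos t,\qquad t\in\operatorname{spec}(\mathsf T_j\oplus\mathsf T_{j-1}\oplus\mathsf T_{j-2}).
\]
\end{theorem}

For functions, $\mathsf T_0$ is the random walk on the set of boundary hypersurfaces whose weights are the volumes of the corners. Thus the exponents vary continuously with the metric, and in Section \ref{exfun} we give three-dimensional examples where they are irrational.

Our last result shows that Theorems \ref{main1} and \ref{main2} fail in every higher codimension.

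\begin{theorem}\label{main4}
For every $j\ge3$ there is a complete manifold with corners of codimension $j$ on which the Laplace--Beltrami operator on functions has infinitely many $L^2$-eigenvalues $\tau_n$ converging to a finite limit $\tau$. They satisfy $\tau-\tau_n\ge e^{-Cn}$ for some $C>0$. For $j=3$ there is an example of dimension five.
\end{theorem}

This is a geometric Efimov effect. The original effect and its variational proof are in \cite{Ef70,OS79}. Related mechanisms involving resonant lines and planes were predicted by Nishida and Tan \cite{NT11,Ta12}.

The proof of Theorem \ref{main1} uses three ideas from elsewhere. We represent a solution in overlapping half-spaces, as in \cite{BFT18}. Its scattering amplitude satisfies functional equations of the type used by Malyuzhinets \cite{Ma58} for diffraction by a wedge. Admissible functions are a finitely generated version of the Hahn meromorphic functions of J.~M\"uller and Strohmaier \cite{JMS14}. The main new step is to regard the amplitude as a multivalued function on the conic $pq=\kappa^2/4$, where $\kappa$ is a constant multiple of $\lambda$, and to solve the functional equations uniformly as this conic degenerates. This yields a Fredholm problem on a space independent of $\lambda$.

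Section \ref{two} treats scattering on $Z$. Sections \ref{three} and \ref{four} derive and solve the functional equations. Theorems \ref{main1}(i) and \ref{main2} are proved in Section \ref{five}, and Theorems \ref{main1}(ii) and \ref{main3} in Section \ref{six}. Section \ref{seven} contains the examples and the proof of Theorem \ref{main4}.

\section{Stationary scattering theory on the boundary hypersurfaces}\label{two}

Fix $\tau$ and $\rho$. Let $X_t\subset X$ and $Z_t\subset Z$ be the compact sets where neither $x$ nor $y$ exceeds $t$. After enlarging $X_0$ and shifting the coordinates, the product structure holds for $x,y\ge-2$ and $\rho$ is supported in $X_{-1}$. This does not change $S_\tau$. We pull back sections from $X$ to $\R^+\times Z$ without change of notation, so that
\begin{equation}\label{sym}
u(y,x)=\iota u(x,y)\qquad (x,y\ge0).
\end{equation}
In weights we put $y=0$ on $M$, and we let $\dd=\max(x,y)$, extended by $0$ to $X_0$. We write $D_x=-\I\partial_x$, $H^j$ for Sobolev spaces, and $\Pi$ for the orthogonal projection of $L^2(Y)$ onto $V$. Fix $\chi\in C^\infty(\R)$ equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$.

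As in \cite{Ca11a}, we use complex scaling to damp the channels that are open at the energy $\tau$. Let $\theta=\pi/8$. Choose a smooth $\varphi\colon\R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Define $\Delta_\theta$ and $\Delta_{Z,\theta}$ by replacing $\partial_x$ with $e^{-\I\theta\varphi(x)}\partial_x$, and likewise for $y$.

\begin{lem}\label{scaling}
The operator $\Delta_{Z,\theta}-z\colon H^2\to L^2$ is invertible for $\Im z>0$. The operator $\Delta_\theta-z$ is invertible outside a discrete subset of this half-plane. Cut off on both sides to $Z_{-1}$, respectively $X_{-1}$, the inverses agree with the resolvents of $\Delta_Z$ and $\Delta$.
\end{lem}

\begin{proof}
By G\aa rding's inequality both operators are invertible for $\Re z\ll0$, also when $\theta$ is replaced by any complex parameter near $[0,\pi/8]$. For imaginary parameters they are the original operators in new coordinates, unchanged on $Z_{-1}$ and $X_{-1}$. By analyticity the cut-off inverses do not depend on the parameter.

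Let $\Im z>0$. Since $e^{-2\I\theta}\xi^2+\Delta_Y-z$ is invertible for real $\xi$, the operator $\Delta_{Z,\theta}-z$ is Fredholm and its inverse is meromorphic. The leading coefficient at a pole has a kernel $\sum\psi_j\otimes\psi_j'$, where the $\psi_j$ are independent solutions of the equation and the $\psi_j'$ are independent solutions of its transpose. They remain independent on $Z_{-1}$. Indeed, $Z_{-1}$ contains a piece of the cylinder, on which the coefficients in an eigenbasis of $\Delta_Y$ satisfy ordinary differential equations. So cutting off does not lower the order of a pole. As $\Delta_Z$ is self-adjoint, there are no poles.

By Fourier transform in $x$, the operator $e^{-2\I\theta}D_x^2+\Delta_{Z,\theta}-z$ is now invertible on $\R\times Z$. Patch its inverse with an interior parametrix, using cut-off functions in $x$ with small derivatives. This inverts $\Delta_\theta-z$ on either side up to a small plus a compact operator. The analytic Fredholm theorem completes the proof.
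\end{proof}

Put
\[
P=e^{2\I\theta}(\Delta_\theta-\tau),\qquad P_Z=e^{2\I\theta}(\Delta_{Z,\theta}-\tau),\qquad A=e^{2\I\theta}(\Delta_Y-\tau).
\]
Then $P=D_x^2+P_Z$ for $x\ge0$, and $P_Z=D_y^2+A$ for $y\ge0$. Call $\kappa>0$ \emph{good} if $P+\kappa^2$ is invertible. This holds outside a discrete subset of $(0,\infty)$, and then
\begin{equation}\label{kl}
R(\lambda)=e^{2\I\theta}\rho(P+\kappa^2)^{-1}\rho,\qquad \lambda=\I e^{-\I\theta}\kappa .
\end{equation}

Let $\cO$ be the $\delta_0$-neighborhood of $[0,\infty)$ in $\C$. For small $\delta_0$ and $k\in\cO$ we have $\Re\sqrt{A+k^2}\ge2\delta_0$ on $V^\perp$. On $V$ we put $\sqrt{A+k^2}=k$. A section over $Z$ is \emph{$k$-outgoing} if it equals $e^{-(y-t)\sqrt{A+k^2}}\phi$ for $y\ge t$, with some $t$ and $\phi$. Let $r_0(k)$ be the operator on $\R\times Y$ with kernel $e^{-|y-y'|\sqrt{A+k^2}}/(2\sqrt{A+k^2})$. For $k>0$ put $r(k)=(P_Z+k^2)^{-1}$. If $G$ is supported in $y\ge1$, then
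\begin{equation}\label{rr}
r(k)G=\chi r_0(k)G-r(k)[D_y^2,\chi]r_0(k)G .
\end{equation}
For $v\in V$ and sections $G$ over $Z$ define
\begin{align}
E(k)v&=\chi e^{ky}v-r(k)[D_y^2,\chi]e^{ky}v,\nonumber\\
\ell(k)G&=\int_0^\infty e^{ky}\,\Pi\bigl(\chi G+[D_y^2,\chi]r(k)G\bigr)\,dy.\label{ell}
\end{align}
Finally, define $S(k)$ by $\Pi E(k)v=e^{ky}v+e^{-ky}S(k)v$ for $y\ge0$.

\begin{lem}\label{cyl}
Let $\delta_0$ be sufficiently small and $0<c\le\delta_0$.
\begin{enumerate}
\item[(i)] $r(k)\colon e^{-cy}L^2\to e^{cy}H^2$ is holomorphic for $k\in\cO\setminus\{0\}$ with $\Re k>-c$. If $\Re k>0$, it is bounded $L^2\to H^j$ for $j=0,1,2$, with norm $O(|k|^{j-2})$ as $k\to\infty$ in $\cO$.
\item[(ii)] $r(k)=k^{-2}r_{-2}+O(|k|^{-1})$ near $0$, and the range $\cN$ of $r_{-2}$ is a finite-dimensional space of bounded sections with vanishing $V$-component.
\item[(iii)] For $|k|<\delta_0$ and $|\Re k|<c$, the maps $S(k)$, $E(k)\colon V\to e^{cy}H^2$ and $\ell(k)\colon e^{-cy}L^2\to V$ are holomorphic, and
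\begin{gather*}
S(-k)S(k)=1,\qquad E(k)=E(-k)S(k),\qquad \ell(-k)=S(-k)\ell(k),\\
r(k)-r(-k)=\frac1{2k}E(-k)\ell(k).
\end{gather*}
\item[(iv)] $S(0)=S_\tau$, and this is a self-adjoint involution.
\end{enumerate}
\end{lem}

\begin{proof}
The usual parametrix for a cylindrical end \cite{Gu89,Me93}, made from $r_0(k)$ and $r(k_0)$ with $k_0$ large, continues $r(k)\colon L^2_{\rm comp}\to H^2_{\rm loc}$ meromorphically to $\cO$, with singular parts of finite rank. G\aa rding's inequality gives the bounds for large $k$, and there are no poles on $(0,\infty)$ by Lemma \ref{scaling}. After shrinking $\delta_0$, the only possible pole is $0$. By analytic continuation, for compactly supported $G$ and $k\ne0$ the section $r(k)G$ is the unique $k$-outgoing solution of $(P_Z+k^2)U=G$. Together with \eqref{rr}, this proves (i).

As $k\downarrow0$, the cut-off of $k^2r(k)$ to $Z_{-1}$ converges strongly to the cut-off of the eigenprojection of $\Delta_Z$ at $\tau$. As in the proof of Lemma \ref{scaling}, the pole therefore has order at most two. Moreover, the factors $\psi_j$ and $\psi_j'$ of $r_{-2}$ agree on $Z_{-1}$ with $L^2$-eigensections and their conjugates. The $V$-component of such an eigensection is affine in $y$, hence zero. Thus $\Pi r_{-2}=0$ on the cylinder, and $r_{-2}$ annihilates $V$-valued sections supported there. The elements of $\cN$ are $0$-outgoing, hence bounded. This proves (ii).

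For compactly supported $G$, integration by parts in \eqref{ell} gives
\[
\Pi r(k)G=\frac1{2k}e^{-ky}\ell(k)G\qquad(y\gg0).
\]
If $G$ is also $V$-valued and supported in $y\ge1$, then \eqref{rr} gives
\[
r(k)G=\frac1{2k}E(k)\int e^{-ky}G\,dy\qquad\text{on }Z_1.
\]
Both left sides have at most a simple pole. Hence $\ell$ and $E|_{Z_1}$ are holomorphic at $0$, and then so are $S$ and $E$. The sections $E(k)v-E(-k)S(k)v$ and $r(k)G-(2k)^{-1}E(-k)\ell(k)G$ are $(-k)$-outgoing. By uniqueness they equal $0$ and $r(-k)G$. Comparing $V$-components yields the other two identities, and density completes (iii).

For (iv), let $k=-\I e^{\I\theta}\lambda$ with $\lambda>0$, and let $\gamma(y)=\int_0^ye^{\I\theta\varphi}$. For $y\le-1$ we have $\gamma(y)=y-y_0$ with a complex constant $y_0$. The $V$-component of $E(k)v$ is $e^{-\I\lambda\gamma}v+e^{\I\lambda\gamma}S(k)v$. Its other modes are multiples of $e^{\I\lambda_j\gamma}$, with $\lambda_j$ positive or positive imaginary. Replacing $\gamma$ by $y-y_0$ gives the generalized eigensection from the introduction, up to a scalar, and $\widetilde S(\lambda)=e^{-2\I\lambda y_0}S(k)$. Green's formula shows that $\widetilde S(\lambda)$ is uniquely determined and is a contraction. So $S(0)=S_\tau$ is a contraction with square $1$. It is therefore unitary and self-adjoint.
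\end{proof}

We also need to apply $r$ and $\ell$ to exponentials. For $\phi\in L^2(Y)$ put $e_s\phi=1_{y\ge1}e^{-sy}\phi$.

\begin{lem}\label{expo}
Let $0<\delta\le\delta_0$. The family $r(k)e_s\colon L^2(Y)\to e^{\delta y}H^2$ continues holomorphically from $k,s>0$ to
\[
k\in\cO\setminus\{0\},\qquad \Re k>-\delta,\qquad\Re s>-\delta,\qquad k+s\neq0 .
\]
Its norm into $e^{\delta y}H^j$ is $O(|k|^{j-2})$ as $k\to\infty$, locally uniformly in $s$. The family $\ell(k)e_s$ continues holomorphically to $|k|<\delta_0$, $|\Re k|<\delta$, $\Re s>-\delta$, $s\ne\pm k$.
\end{lem}

\begin{proof}
On $V^\perp$ the operator $r_0(k)$ is holomorphic from $e^{\delta y}L^2$ to $e^{\delta y}H^2$. For large $k$ this is also true on $V$, and the stated bounds hold for $r_0(k)$. With $y_+=\max(y,1)$ we have
\[
\Pi r_0(k)e_s\phi=\frac1{2k}\left(\int_1^{y_+}e^{-k(y-y')-sy'}dy'+\frac{e^{ky-(k+s)y_+}}{k+s}\right)\Pi\phi .
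\]
The first claim now follows from \eqref{rr}. For the second use \eqref{ell}, whose first term is $e^{k-s}\Pi\phi/(s-k)$. There is no pole along $k=0$, since there is none when $s>0$.
\end{proof}

\section{The scattering amplitude and its functional equations}\label{three}

Fix $0<\varepsilon<\delta_0/4$, to be restricted once more in Section \ref{four}, and put $\delta=0.9\,\varepsilon$ and $\varepsilon_+=1.2\,\varepsilon$. From now on $\kappa>0$ is small compared with $\varepsilon$. For $w\in\C$ we use the notation
\begin{gather*}
\mu=\kappa/2,\qquad\omega=e^{\I w},\qquad p=\mu\omega,\qquad q=\mu/\omega,\\
\sigma=p+q=\kappa\cos w,\qquad k=-\I(p-q)=\kappa\sin w,
\end{gather*}
with $\log p=\log\mu+\I w$ and $\log q=\log\mu-\I w$. Let $\cS$ be the horizontal strip $|p|,|q|\le\varepsilon_+$, and let $\cR\subset\cS$ be the rectangle $|\Re w|\le\pi/4$. Since $1.2/\sqrt2$ lies between $0.8$ and $0.9$,
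\begin{equation}\label{geom}
|\Re k|<\delta\ \text{ on }\cR,\qquad |\Im k|>0.8\,\varepsilon\ \text{ on the horizontal sides of }\cR,
\end{equation}
with margins independent of $\kappa$. Let $\cC$ be the segment $\Re w=0$, $\sigma\le\varepsilon$, oriented by increasing $p$.

For a section $F$ supported in $[0,1]\times Z$ put $\widehat F(\sigma)=\int e^{\sigma x}F\,dx$ and
\[
\cW F=\frac1{2\pi\I}\int_{\Re\sigma=\varepsilon}e^{-\sigma x}\,r\bigl(\sqrt{\kappa^2-\sigma^2}\bigr)\widehat F(\sigma)\,d\sigma,
\qquad \cA F(w)=\ell(k)\widehat F(\sigma).
\]
The principal square root satisfies $|\Im\sqrt{\kappa^2-\sigma^2}|\le|\Re\sigma|$, so it lies in $\cO$ when $0\le\Re\sigma\le\varepsilon$. By Plancherel's theorem and Lemma \ref{cyl}(i),
\begin{equation}\label{Wbound}
\cW\colon e^{-cy}L^2\to e^{-\varepsilon x+cy}H^2(\R\times Z)\qquad(0<c\le\delta_0).
\end{equation}
We shall use sections of the form
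\begin{equation}\label{form}
F=F_0+\int_{[\kappa,\varepsilon]}e_s\,m(ds),\qquad F_0\in e^{-\delta y}L^2,
\end{equation}
where $m$ is a finite measure with values in $L^2([0,1]\times Y)$. If $|\Re w|<\pi/2$, then $\pm k\notin[\kappa,\infty)$. By Lemma \ref{expo} and \eqref{geom}, the function $\cA F$, initially defined for $|\Re k|<\kappa$, therefore continues holomorphically to a neighborhood of $\cR$.

\begin{pro}\label{rep}
Let $\kappa$ be good, $f\in L^2(X_{-1})$, $u=(P+\kappa^2)^{-1}f$ and $F=[D_x^2,\chi(x)]u$. Then $F$ has the form \eqref{form}. The \emph{amplitude} $a=\cA F$ extends holomorphically to $\cS$, and
\begin{equation}\label{fe}
a(-w)=S(-k)a(w),\qquad a(\pi/2-w)=\iota a(w).
\end{equation}
Moreover, there is $\psi\in\cN$ such that on $[1,\infty)\times Z$
\begin{equation}\label{half}
u=\cW F+e^{-\kappa x}\psi+\frac1{8\pi}\int_\cC e^{-\sigma x}E(-k)\,a\,\frac{dp}p .
\end{equation}
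\end{pro}

\begin{proof}
On $\R\times Z$ we have $(D_x^2+P_Z+\kappa^2)\chi(x)u=F$. Hence
\begin{equation}\label{four-inv}
\chi(x)u=\frac1{2\pi\I}\int_{\I\R}e^{-\sigma x}r\bigl(\sqrt{\kappa^2-\sigma^2}\bigr)\widehat F(\sigma)\,d\sigma .
\end{equation}
Let $0<c<\kappa$. For $0\le\Re\sigma\le c$ the square root has real part at least $\sqrt{\kappa^2-c^2}$. Moving the contour gives $\chi(x)u\in e^{-cx}H^2$, and then $F\in e^{-cy}L^2$ by \eqref{sym}. Thus $a$ is defined where $|\Re k|<\kappa$ and $|k|<\delta_0$, in particular on $\cC$ and on $(-\pi/2,\pi/2)$. There the first equation in \eqref{fe} follows from Lemma \ref{cyl}(iii). It shows that $E(-k)a$ is even in $w$.

Now move the contour in \eqref{four-inv} to $\Re\sigma=\varepsilon$, working in $e^{cy}L^2$. We pick up an integral around the cut $[\kappa,\varepsilon]$. The term $r_{-2}/(\kappa^2-\sigma^2)$ contributes a residue $e^{-\kappa x}\psi$, and the remaining singularity at $\sigma=\kappa$ is integrable. The upper side of the cut corresponds to the half $p\ge q$ of $\cC$. There the square root equals $k$, and $d\sigma=\I k\,dp/p$. By Lemma \ref{cyl}(iii) the cut contributes
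\[
\frac1{2\pi\I}\int_\kappa^\varepsilon e^{-\sigma x}\bigl(r(k)-r(-k)\bigr)\widehat F(\sigma)\,d\sigma
=\frac1{4\pi}\int_{\cC\cap\{p\ge q\}}e^{-\sigma x}E(-k)\,a\,\frac{dp}p .
\]
This proves \eqref{half}. By \eqref{sym}, the values of $F$ for $y\ge1$ are obtained from \eqref{half} by exchanging $x$ and $y$. In view of \eqref{Wbound}, $F$ has the form \eqref{form}, and so $a$ is holomorphic near $\cR$.

Let $0<w<\pi/2$, so that $0<\sigma,k<\kappa$. We claim that
\begin{equation}\label{far}
a(w)=\iint e^{\sigma x+ky}(D_x^2+D_y^2+\kappa^2)\bigl(\chi(x)\chi(y)\Pi u\bigr)\,dx\,dy .
\end{equation}
The integrand is supported in the two half-strips where $x\le1$ or $y\le1$, so the integral converges absolutely. Since $\int e^{\sigma x}\chi(x)u\,dx=r(k)\widehat F(\sigma)$, integration in $x$ reduces it to \eqref{ell}. This proves the claim. Now \eqref{sym} gives the second equation in \eqref{fe} on $(0,\pi/2)$. The two equations imply
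\begin{equation}\label{quarter}
a(w+\pi/2)=\iota S(-k)a(w)
\end{equation}
near $w=-\pi/4$, hence along the left side of $\cR$. Since $S$ is invertible, \eqref{quarter} continues $a$ to all of $\cS$.
\end{proof}

\section{Solutions of the functional equations at low energy}\label{four}

In this section and the next two, regular and admissible functions of $\kappa$ are understood to be built from monomials with exponents in $\Gamma_\tau$.

Applying \eqref{quarter} four times gives
\begin{equation}\label{mono}
a(w+2\pi)=N(p,q)a(w),\qquad N(0,0)=(\iota S_\tau)^4,
\end{equation}
where $N$ is a holomorphic function of two independent variables near $0\in\C^2$. Write $N(0,0)=e^{2\pi\I B_0}$, with $B_0$ self-adjoint and with eigenvalues $b\in(-\frac12,\frac12]$. Let $\Pi_b$ be the eigenprojections of $B_0$, with $\Pi_0=0$ if $0$ is not an eigenvalue. Let $\Pi_b(p,q)$ be the nearby Riesz projections of $N(p,q)$, and put $T=\sum_b\Pi_b(p,q)\Pi_b$. Then $T^{-1}NT$ commutes with $B_0$, and so
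\[
T^{-1}NT=e^{2\pi\I B},\qquad B=B_0+C(p,q),\qquad C(0,0)=0,\qquad[B_0,C]=0 .
\]
We choose $\varepsilon$ so small that $T^{\pm1}$ and $C$ are holomorphic near the bidisc $|p|,|q|\le2\varepsilon$.

The matrix $Tp^B$ solves \eqref{mono}. For fixed $q$, however, it contains the factor $\mu^{2C(p,q)}$, whose exponents vary with $q$. We remove this factor by a Birkhoff factorization.

Consider the Wiener algebra of loops on $|\omega|=1$ with values in the matrices commuting with $B_0$. Since $C(0,0)=0$, the loop $\mu^{2C(\mu\omega,\mu/\omega)}$ is a holomorphic function of $(\mu,\mu\log\mu)$ with values in this algebra, equal to $1$ at the origin. Let $g_1$ range over series in $\omega^{-1}$ with constant term $1$, and $g_2$ over series in $\omega$. The map $(g_1,g_2)\mapsto g_2g_1^{-1}$ has invertible derivative at $(1,1)$. Hence
\begin{equation}\label{birk}
\mu^{2C}g_1=g_2\qquad\text{on }|\omega|=1,
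\end{equation}
where $g_1$ and $g_2$ depend holomorphically on $(\mu,\mu\log\mu)$ and tend to $1$. Define
\begin{equation}\label{Phi}
\Phi=\begin{cases}Tp^{B}g_1,&|\omega|\ge1,\\ Tq^{-B}g_2\,\mu^{2B_0},&|\omega|\le1.\end{cases}
\end{equation}
The two expressions agree on $|\omega|=1$ by \eqref{birk}. So $\Phi$ is holomorphic and invertible on $\cS$, and it solves \eqref{mono}. We record the property for which it was constructed.
\begin{itemize}
\item[$(*)$] If $\log p$ ranges over a fixed compact set, then $\Phi$ and its inverse are regular functions of $\kappa$ with integer exponents. If $\log q$ does, the same holds for $\Phi\mu^{-2B_0}$.
\end{itemize}

Let $\cH$ be the Hardy--Hilbert space of $V$-valued holomorphic functions on the disc of radius $1.1\,\varepsilon$ which vanish at $0$. For $h=(h_0,h^+,h^-)\in V\oplus\cH\oplus\cH$ put
\begin{equation}\label{ah}
a_h=\Phi\cdot\bigl(h_0+h^+(p)+\mu^{-2B_0}h^-(q)\bigr).
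\end{equation}

\begin{lem}\label{laurent}
Every holomorphic solution $a$ of \eqref{mono} on $\cS$ has the form $a_h$. The function $h^+$ is the positive-frequency part of $\Phi^{-1}a$ on the circle $|p|=\varepsilon_+$. The function $h^-$ is the positive-frequency part, in the variable $q$, of $\mu^{2B_0}\Phi^{-1}a$ on $|q|=\varepsilon_+$.
\end{lem}

\begin{proof}
The function $\Phi^{-1}a$ is $2\pi$-periodic in $w$. Take its Laurent expansion in $\omega$.
\end{proof}

As $\kappa\to0$, the segment $\cC$ tends in the $(p,q)$-plane to $\cC_0=([0,\varepsilon]\times\{0\})\cup(\{0\}\times[0,\varepsilon])$.

\begin{pro}\label{neck}
Let $\Psi(p,q,\kappa)$ be holomorphic near $\cC_0\times\{0\}$, with values in the linear maps from $V$ to a Banach space. Then the operator
\[
h\mapsto\int_\cC\Psi\,a_h\,\frac{dp}p
\]
is an admissible function of $\kappa$. Its restriction to $\{h_0=0\}$ is bounded as $\kappa\to0$.
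\end{pro}

\begin{proof}
Choose $\varepsilon_1>0$ so small that $\Psi$ is holomorphic for $|p|,|q|\le2\varepsilon_1$. The part of the integral where $p\ge\varepsilon_1$ ends at $p=\frac12(\varepsilon+\sqrt{\varepsilon^2-\kappa^2})$, which is holomorphic in $\kappa$. This part is admissible by $(*)$, and so is the part where $q\ge\varepsilon_1$.

For the inner part $p,q\le\varepsilon_1$ we put
\[
\Lambda(L)=(e^{LB}-\Pi_0)(e^{2\pi\I B}-1)^{-1}.
\]
On $\ker B_0$ this means the function $(e^{L\zeta}-1)/(e^{2\pi\I\zeta}-1)$ of $\zeta=C$. For small $\varepsilon_1$, the matrix $\Lambda$ is holomorphic in $L\in\C$ and $|p|,|q|\le2\varepsilon_1$. It satisfies $\Lambda(L+2\pi\I)-\Lambda(L)=e^{LB}$. Hence the functions
\[
\Theta_+=T\Lambda(\log p)g_1\quad(|\omega|\ge1),\qquad
\Theta_-=T\Lambda(-\log q)g_2\,\mu^{2B_0}\quad(|\omega|\le1)
\]
satisfy $\Theta_\pm(w+2\pi)-\Theta_\pm(w)=\Phi(w)$. On $|\omega|=1$, equation \eqref{birk} gives
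\begin{equation}\label{jump}
\Theta_+-\Theta_-=T\,\Pi_0\Lambda(2\log\mu)\,g_1 .
\end{equation}

The functions $\Psi$ and $\Phi^{-1}a_h$ are periodic in $w$. Apply Cauchy's theorem to $\Psi\Theta_\pm\Phi^{-1}a_h$ on the two rectangles with $0\le\Re w\le2\pi$ and $\mu\le|p|\le\varepsilon_1$, respectively $\mu\le|q|\le\varepsilon_1$. The vertical sides add up to the inner part of our integral. That part is therefore a sum of three integrals over horizontal sides. The two on $|p|=\varepsilon_1$ and $|q|=\varepsilon_1$ are admissible by the formulas for $\Theta_\pm$ and \eqref{ah}. The one on $|\omega|=1$ involves only the difference \eqref{jump}, which is $\log\mu$ times a holomorphic function of $(\mu,\mu\log\mu)$. It is admissible as well.

For the bound, consider the half of $\cC$ where $p\ge q$. There $C=O(p)$, so $p^C$ is bounded. Since $C$ and $g_1$ commute with $B_0$, for $h_0=0$ we obtain
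\[
|a_h|\lesssim\sum_bp^b\bigl(p+\mu^{-2b}q\bigr)\|h\|=\sum_b\bigl(p^{1+b}+q^{1-b}\bigr)\|h\|\lesssim p^{1/2}\|h\|.
\]
In the same way $|a_h|\lesssim q^{1/2}\|h\|$ on the other half. The integrals of these bounds against $dp/p$ are bounded uniformly in $\kappa$.
\end{proof}

\section{The resolvent near a threshold}\label{five}

Put $\Sigma=[1,\infty)\times[0,1]\times Y$. We encode a solution by an element $\xi=(u_0,v,h,\psi)$ of the Hilbert space
\[
\cB=H^1(X_1)\oplus e^{-\delta x}H^1(\Sigma)\oplus(V\oplus\cH\oplus\cH)\oplus\cN,
\]
which does not depend on $\kappa$. The subspace $\cB'=\{h_0=0,\ \psi=0\}$ has finite codimension. For $\xi\in\cB$ define on $[1,\infty)\times Z$
\[
I\xi=e^{-\kappa x}\psi+\frac1{8\pi}\int_\cC e^{-\sigma x}E(-k)\,a_h\,\frac{dp}p .
\]
On $[0,1]\times Z$ let $F_\xi=[D_x^2,\chi(x)]u_\xi$, where $u_\xi=u_0$ for $y\le1$ and $u_\xi(x,y)=\iota(v+I\xi)(y,x)$ for $y>1$. Then $F_\xi$ has the form \eqref{form}. The region $x>\max(1,y)$ parametrizes $X\setminus X_1$ up to a null set, so we can define a section $J\xi$ over $X$ by
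\[
J\xi=u_0\ \text{ on }X_1,\qquad J\xi=\cW F_\xi+I\xi\ \text{ for }x>\max(1,y).
\]

\begin{lem}\label{adm}
The following operators on $\cB$ are admissible, and their restrictions to $\cB'$ are regular:
\begin{enumerate}
\item[(i)] $\xi\mapsto\cW F_\xi\in e^{-\varepsilon x+\delta y}H^2(\R\times Z)$;
\item[(ii)] the restriction of $\cA F_\xi$ to either horizontal side of $\cR$, as an $L^2$-function of $\Re w$;
\item[(iii)] $\xi\mapsto J\xi\in e^{2\delta\dd}L^2(X)$.
\end{enumerate}
For fixed $\kappa>0$ we have $J\xi\in e^{c\dd}L^2(X)$ for every $c>0$.
\end{lem}

\begin{proof}
Marking the integration variables by primes, we have
\begin{equation}\label{Fxi}
F_\xi=F_0+e_\kappa m_\psi+\frac1{8\pi}\int_\cC e_{\sigma'}\,m(k')\,a_h\,\frac{dp'}{p'} .
\end{equation}
Here $F_0\in e^{-\delta y}L^2$ is a bounded linear function of $(u_0,v)$ which does not involve $\kappa$. The sections $m_\psi=\iota[D^2,\chi]\psi$ and $m(k')=\iota[D^2,\chi]E(-k')$ have their cylinder variable renamed $x$.

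In $\cW$, the square root equals $\mp\I\sigma(1-\kappa^2/\sigma^2)^{1/2}$ for $\pm\Im\sigma>0$. It is holomorphic in small complex $\kappa$ and lies within $O(|\kappa|^2)$ of the half-lines $[0,\infty)\mp\I\varepsilon$. In particular it stays away from $0$ and from $-s$ for $s$ near $[0,\varepsilon]$. By Lemmas \ref{cyl}(i) and \ref{expo} and Plancherel's theorem, $\cW$ is holomorphic in $\kappa$ on $e^{-\delta y}L^2$, and $\cW e_s$ is holomorphic in $(s,\kappa)$ near $[0,\varepsilon]\times\{0\}$, with values in the space in (i). So the first two terms of \eqref{Fxi} give holomorphic functions of $\kappa$, and Proposition \ref{neck} applies to the third. The same argument applies to (ii), because $k$ and $\sigma$ are holomorphic in $\kappa$ on the horizontal sides of $\cR$ and satisfy \eqref{geom}.

Near $\cC_0$ the function $e^{-\sigma x}E(-k)$ is holomorphic with values in $e^{\delta(x+y)}L^2$. So Proposition \ref{neck} applies to $I$, and with (i) this gives (iii). All three operators are bounded on $\cB'$ as $\kappa\to0$, hence regular there by Lemma \ref{field}.

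Finally, for fixed $\kappa>0$ the section $I\xi$ is bounded, since $k$ is imaginary on $\cC$. Also $F_\xi\in e^{-cy}L^2$ for all small $c>0$, so the last claim follows from \eqref{Wbound}.
\end{proof}

Choose a parametrix $Q$ of $P$, with $QP=1-Q'$ and $Q'$ smoothing, such that both kernels are supported close to the diagonal. Extend $\cA F_\xi$ from the horizontal sides of $\cR$ to $-\pi/4\le\Re w\le7\pi/4$ by the rule \eqref{quarter}. From this extension define $\tilde h^\pm\in\cH$ by the prescription of Lemma \ref{laurent}. Put
\begin{align*}
\cK\xi&=\bigl((Q'-\kappa^2Q)J\xi|_{X_1},\ \cW F_\xi|_\Sigma,\ (h_0,\tilde h^+,\tilde h^-),\ \psi\bigr),\\
Lf&=(Qf|_{X_1},0,0,0).
\end{align*}

\begin{pro}\label{fix}
The family $\cK$ is admissible with values in the compact operators on $\cB$. It preserves $\cB'$, and its restriction to $\cB'$ is regular. For every small good $\kappa$ and every $f\in L^2(X_{-1})$ there is $\xi\in\cB$ with
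\[
\xi=\cK\xi+Lf,\qquad J\xi=(P+\kappa^2)^{-1}f,
\]
such that $a_h$ is the amplitude of this solution.
\end{pro}

\begin{proof}
Admissibility and regularity follow from Lemma \ref{adm} and $(*)$. The components $h_0$ and $\psi$ are copied, so $\cB'$ is preserved. The other components factor through fixed compact embeddings. These are $H^2(X_1)\subset H^1(X_1)$, the embedding $e^{-\varepsilon x}H^2(\Sigma)\subset e^{-\delta x}H^1(\Sigma)$, and the restriction from the disc of radius $1.2\,\varepsilon$ to that of radius $1.1\,\varepsilon$.

Given $f$, take $u,F,a,\psi$ from Proposition \ref{rep}. Put $u_0=u|_{X_1}$ and $v=\cW F|_\Sigma$, and write $a=a_h$ by Lemma \ref{laurent}. Then \eqref{half} gives $F_\xi=F$ and $J\xi=u$. Hence $\tilde h^\pm=h^\pm$. Since $u=Qf+(Q'-\kappa^2Q)u$, the fixed point equation holds.
\end{proof}

We do not claim that $1-\cK$ is injective. It is used only to reduce the problem to finitely many unknowns, which are then found from the differential equation.

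\begin{proof}[Proof of Theorem \ref{main1}(i)]
The limit of $\cK|_{\cB'}$ as $\kappa\to0$ is compact. So there is an orthogonal projection $\varpi$ of finite rank $n$, with kernel in $\cB'$, such that $\cK(1-\varpi)$ is regular and has norm less than $1/2$ for small $\kappa$. For $c\in\operatorname{ran}\varpi\cong\C^n$ put
\[
\Xi(f,c)=\bigl(1-\cK(1-\varpi)\bigr)^{-1}(Lf+\cK c).
\]
The operator $\Xi$ is admissible, and $\Xi(\cdot,0)$ is regular with values in $\cB'$. The element $\xi$ of Proposition \ref{fix} equals $\Xi(f,\varpi\xi)$.

We impose on $\xi=\Xi(f,c)$ the equations
\begin{equation}\label{extra}
(P+\kappa^2)J\xi=f,\qquad a_h(-w)=S(-k)a_h(w)\quad(\Re w=0,\ \varepsilon/2\le p\le\varepsilon).
\end{equation}
The second one is needed only in Section \ref{six}. The system has the form $\beta(\kappa)c=\alpha(\kappa)f$, where $\alpha$ and $\beta$ are admissible families of operators into the Banach space $e^{2\delta\dd}H^{-2}(X)\oplus C([\varepsilon/2,\varepsilon],V)$. Here $\dd$ is replaced by a smooth equivalent with bounded derivatives. By Proposition \ref{fix} and \eqref{fe}, the system is solvable for every $f$ and every small good $\kappa$.

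The scalar admissible germs form a field $\mathbb F$ (Lemma \ref{field}). Each continuous functional $\phi$ on the target gives a row $\phi\beta\in\mathbb F^n$. Choose $\phi_1,\dots,\phi_l$ such that the rows $\phi_j\beta$ form a basis of the span of all these rows. By linear algebra over $\mathbb F$, there is an admissible operator $\mathsf c(\kappa)\colon L^2(X_{-1})\to\C^n$ with $\phi_j\beta\mathsf c=\phi_j\alpha$ for all $j$. For any other $\phi$ write $\phi\beta=\sum t_j\phi_j\beta$ with $t_j\in\mathbb F$. Solvability gives $\phi\alpha=\sum t_j\phi_j\alpha$ at all small good $\kappa$, hence as germs. Therefore $\phi(\beta\mathsf c-\alpha)=0$ for all $\phi$, and $\beta\mathsf c=\alpha$ by Lemma \ref{field}.

Thus
\begin{equation}\label{xif}
\xi_f=\Xi(f,\mathsf cf)
\end{equation}
satisfies \eqref{extra} for all small $\kappa$. If $\kappa$ is good, then $P+\kappa^2$ remains invertible after conjugation with $e^{c\dd}$ for sufficiently small $c>0$. The last statement of Lemma \ref{adm} and elliptic regularity now give
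\[
(P+\kappa^2)^{-1}f=J\xi_f=J\Xi(f,0)+J\Xi(0,\mathsf cf).
\]
The first term is regular. The second is admissible and has rank at most $n$.

Since $\log\kappa-\log\lambda$ is constant, these properties and the set of exponents are unchanged when we pass to the variable $\lambda$. By \eqref{kl} and the identity theorem, the resulting formula for $R(\lambda)$ holds for all small $\lambda$ with $0<\arg\lambda<\pi/2$. All its exponents lie in $\Gamma_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\Pi_E^\Delta$ be the eigenprojection of $\Delta$ at $E\in\R$. It is the strong limit of $-\I t(\Delta-E-\I t)^{-1}$ as $t\downarrow0$. By unique continuation, multiplication by $\rho$ is injective on eigensections. So $\rho\Pi_E^\Delta\rho$ has the same rank as $\Pi_E^\Delta$.

Fix $\tau$. For small $\lambda\ne0$, the function $R$ is holomorphic across the rays $\arg\lambda=0$ and $\arg\lambda=\pi/2$. Hence $\Pi_E^\Delta=0$ for all $E\ne\tau$ near $\tau$. At $E=\tau$ the regular part of $R$ does not contribute to the limit. Thus $\rho\Pi_\tau^\Delta\rho$ is a strong limit of operators of rank at most $n$, and it has rank at most $n$. Since $\tau$ was arbitrary, compactness completes the proof.
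\end{proof}

\section{The exponents and cohomology}\label{six}

We shall use that a solution of $P+\kappa^2$, or of its transpose, which vanishes on an open set vanishes identically. Indeed, the principal symbol is scalar and takes values in a sector of opening less than $\pi$. On each real line of covectors not passing through $0$, it therefore has exactly one root in each open half-plane. The complex characteristics are thus simple, and Calder\'on's uniqueness theorem applies. The underlying Carleman estimate \cite[Ch.~VIII]{Ho63} absorbs matrix-valued terms of lower order.

Let $\Omega=\{\rho\ne0\}$, and write $a_f$ for the amplitude of $(P+\kappa^2)^{-1}f$.

\begin{lem}\label{span}
For small good $\kappa$, the vectors $a_f(\pi/4)$ with $f\in C_c^\infty(\Omega)$ span $V$.
\end{lem}

\begin{proof}
Fix $\kappa/\sqrt2<c<\kappa$. For arbitrary $f\in C_c^\infty(X)$ let $u=(P+\kappa^2)^{-1}f$. Formula \eqref{four-inv}, with $F+\chi f$ in place of $F$, gives $\|e^{cx}\chi u\|_{H^2}\lesssim\|e^{c\dd}f\|$. So we can define $a_f(\pi/4)$ by \eqref{far}, and
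\[
a_f(\pi/4)=\iint e^{\kappa(x+y)/\sqrt2}\chi(x)\chi(y)\Pi f\,dx\,dy+O(\|e^{c\dd}f\|).
\]
Suppose that $v\in V$ is orthogonal to all the vectors in question. By \eqref{far}, the distribution $f\mapsto\langle a_f(\pi/4),v\rangle$ vanishes on $(P+\kappa^2)C_c^\infty(X)$. It solves the transposed equation and vanishes on $\Omega$, so it is zero. The last formula then shows that $e^{\kappa(x+y)/\sqrt2-c\dd}v$ is square integrable on $x,y\ge1$. Since $\sqrt2\kappa>c$, this forces $v=0$.
\end{proof}

\begin{lem}\label{laplace}
Let $0<\alpha<\delta$, let $G_0$ be entire with $|G_0(x)|\lesssim e^{\alpha|x|}$, and let $g$ be continuous on $[\alpha,\varepsilon]$. If
\[
G(x)=G_0(x)+\int_\alpha^\varepsilon e^{-\sigma x}g(\sigma)\,d\sigma
\]
lies in $e^{-\delta x}L^2(1,\infty)$, then $g=0$ on $(\alpha,\delta)$.
\end{lem}

\begin{proof}
The function $\int_0^\infty e^{sx}G\,dx$ is holomorphic for $\Re s<\delta$. It is the sum of a function holomorphic for $|s|>\alpha$ and the Cauchy transform $\int g(\sigma)(\sigma-s)^{-1}d\sigma$. So the latter has no jump across $(\alpha,\delta)$.
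\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(ii)]
Let $\Gamma'\subset\Gamma_\tau$ be the group generated by $1$ and the exponents of $R$. For an admissible function $G$, let $G^\natural$ be the sum of its terms with exponents outside $\Gamma'$. This is again admissible. The operation $\natural$ commutes with admissible operators that have integer exponents.

Let $f\in C_c^\infty(\Omega)$, let $\xi_f=(u_0,v,h,\psi)$ be given by \eqref{xif}, and put $u=J\xi_f$. Then $(P+\kappa^2)u^\natural=0$, and $u^\natural$ vanishes on $\Omega$. Hence $u^\natural=0$.

By analyticity, the second equation in \eqref{extra} holds on all of $\cC$. On $\Sigma$ we therefore have
\begin{equation}\label{onS}
\Pi u=\Pi\cW F_{\xi_f}+\frac1{4\pi}\int_{\cC\cap\{p\ge q\}}e^{-\sigma x}\bigl(e^{-ky}a_h(w)+e^{ky}a_h(-w)\bigr)\frac{dp}p .
\end{equation}
The first term is admissible with values in $e^{-\varepsilon x}L^2$. For good $\kappa$, Proposition \ref{rep} gives a formula of the same kind with $a_f$ in place of $a_h$. The functions $e^{\pm ky}$ are independent on $[0,1]$. So Lemma \ref{laplace}, applied to the difference, shows that $a_h=a_f$.

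Next we apply $\natural$ to \eqref{onS}. Choose a small $\varepsilon_1$ with $\alpha=5\varepsilon_1<\delta$. By the proof of Proposition \ref{neck}, the part $p\le\varepsilon_1$ of the integral is admissible with values in the Banach space of entire functions of $x$ bounded by a multiple of $e^{\alpha|x|}$. The remaining part is an operator, holomorphic in $\kappa$, applied to $a_h(w)$ and $a_h(-w)$. We regard these as holomorphic functions of $p$ near $[\varepsilon_1,\varepsilon]$, and as such they are admissible by $(*)$. Lemma \ref{laplace} shows that $a_h(\pm w)^\natural$ vanishes for $p$ in an interval, hence identically.

Write $\Phi^{-1}a_h=\sum_{n\in\Z}c_n\omega^n$. By $(*)$, the $\natural$-part of $\sum c_n\mu^{-n}p^n$ vanishes for $p\in[\varepsilon_1,\varepsilon]$, and therefore on the whole annulus $\varepsilon_1\le|p|\le\varepsilon$. So every $c_n$ has its exponents in $\Gamma'$. The same argument in the variable $q$ shows that every $\mu^{2B_0}c_n$ has its exponents in $\Gamma'$.

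Suppose that $2b\notin\Gamma'$ for some eigenvalue $b$ of $B_0$. Then $\Pi_bc_n=0$ for all $n$ and all $f$. By Lemma \ref{field}, the operator $f\mapsto\Pi_bh$ vanishes on $C_c^\infty(\Omega)$ for all small $\kappa$. For good $\kappa$, all vectors $a_f(\pi/4)$ then lie in the proper subspace $\Phi(\pi/4)\ker\Pi_b$. This contradicts Lemma \ref{span}. Hence $\Gamma'=\Gamma_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
For $j$-forms and $\tau=0$, the space $V$ is the part of total degree $j$ in $\Lambda^*\langle dx,dy\rangle\otimes H^*_{dR}(Y)$. We use two results of \cite[\S2 and Theorem 3.1]{MS10} on the scattering matrix of $Z$ at zero. On tangential forms it is the involution $s$ equal to $1$ on $L^*$ and to $-1$ on the orthogonal complement. On normal forms it sends $dy\wedge\phi$ to $-dy\wedge s\phi$.

Hence $S_0=s'\otimes s$, where $s'$ is induced by $dy\mapsto-dy$. Also $\iota=\iota'\otimes\iota^*$, where $\iota'$ exchanges $dx$ and $dy$. The product $\iota's'$ is induced by a rotation through a right angle, so
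\[
(\iota S_0)^4=1\otimes(\iota^*s)^4 .
\]
Decompose $H^*_{dR}(Y)$ into lines and planes invariant under the two reflections $\iota^*$ and $s$. On a line their product is $\pm1$. On an irreducible plane where their fixed lines make the angle $\phi$, it is a rotation through $2\phi$, and the corresponding eigenvalue of $\mathsf T_*$ is $t=\cos2\phi$. Thus $e^{2\pi\I b}=e^{\pm4\I\arccos t}$, that is, $2b\equiv\pm\frac4\pi\arccos t$ modulo $2$. The eigenvalues $t=\pm1$ contribute only integers.
\end{proof}

\section{Examples}\label{seven}

\subsection{The exponents for functions}\label{exfun}
Let $M_i$ be the components of $M$ with nonempty boundary, and put $Y_{ij}=\partial M_i\cap\iota(\partial M_j)$. The space $L^0$ consists of the functions that are constant on each $\partial M_i$, and
\[
(\mathsf T_0\phi)_i=\sum_j\frac{\operatorname{Vol}(Y_{ij})}{\operatorname{Vol}(\partial M_i)}\,\phi_j .
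\]
For a right-angled $n$-gon the eigenvalues are $\cos(2\pi j/n)$, so $\Gamma_0=\Z+\frac8n\Z$. This agrees with separation of variables on a flat cone of angle $n\pi/2$.

Now let $X_0$ be a warped product of a circle over a triangle with three right angles, of product type near the faces. Let the three corner circles have lengths $1$, $1$ and $c$. The eigenvalues of $\mathsf T_0$ are $1$, $-c/(1+c)$ and $-1/(1+c)$. Hence
\[
\Gamma_0=\Z+\Z\cdot\frac4\pi\arccos\frac c{1+c}+\Z\cdot\frac4\pi\arccos\frac1{1+c}.
\]
By Theorem \ref{main1}(ii), irrational powers of $\lambda$ occur in the resolvent for all but countably many $c$.

\subsection{A corner of codimension three}
We prove Theorem \ref{main4}. The notation here is independent of the previous sections. The example has four edges, each carrying a resonant state that decays like $r^{-1/2}$.

Let $\Sigma$ be the plane with the metric $dr^2+f(r)^2d\vartheta^2$, $\vartheta\in\R/2\pi\Z$. Here $f$ is smooth and positive for $r>0$, with $f=r$ near $0$ and $f=2r$ for $r\ge1$. The map $y+\I z=re^{2\I\vartheta}$ is a branched double cover of $\R^2$ and a local isometry for $r\ge1$. Choose a smooth $g$, positive for $r>0$, with $g=r$ near $0$ and $g=r^{-1/2}$ for $r\ge1$. Put
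\[
W=\frac{(fg')'}{fg}-\frac1{f^2}.
\]
Then $W$ vanishes near $0$ and for $r\ge1$, and $(\Delta_\Sigma+W)(g\cos\vartheta)=0$. On the modes $e^{\pm\I\vartheta}$ the operator $\Delta_\Sigma+W$ is nonnegative, because the radial equation has the positive solution $g$. On the mode $e^{\I m\vartheta}$ it is larger by $(m^2-1)/f^2$. Hence $\Delta_\Sigma+W\ge0$ on functions that are odd under $\vartheta\mapsto\vartheta+\pi$.

Take two disjoint smooth curves in the plane $z=0$ of $\R^3$ whose union agrees with the $x$- and $y$-axes outside the unit ball. Let $B$ be the double cover of $\R^3$ branched along them. Over $x\ge2$ identify $B$ with the Riemannian product $[2,\infty)\times\Sigma$, carrying the potential $W$. Do the same over $x\le-2$ and $\pm y\ge2$. Over $|z|\ge2$ take the flat metric and $W=0$. These definitions agree on the overlaps, where the metric is flat and $W=0$. Extend the metric and $W$ smoothly over the remaining compact set, invariantly under the deck transformation. Then $B$ is the complete manifold with corners associated with the preimage of $[-3,3]^3$.

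Let $H$ be the restriction of $\Delta_B+W$ to odd functions. It is nonnegative on functions supported over any one of the six half-spaces above. Apply the IMS localization formula with a partition of unity pulled back from $\R^3$ and homogeneous of degree zero at infinity. It shows that $H$ is bounded below by a function tending to zero at infinity. So $H$ has no negative essential spectrum.

We construct test functions. In the sector $x\ge|y|$ put
\[
\phi=g(r)\cos\vartheta,\qquad y+\I z=re^{2\I\vartheta},\qquad|\vartheta|\le\pi/2,
\]
and extend $\phi$ to $\R^3$ by even reflection in the planes $x=\pm y$. It vanishes on $D=\{z=0,\ xy\le0\}$. Let $R=(x^2+y^2+z^2)^{1/2}$. The cover is trivial over $\{R>4\}\setminus D$, since a generator of the fundamental group of this set encircles two half-axes. Let $\eta\in C_c^\infty(2,\infty)$. Taking $\eta(\log R)\phi$ on one sheet and its negative on the other defines an odd, compactly supported Lipschitz function $u$ on $B$.

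Let $\mathfrak q$ be the quadratic form of $H$. By symmetry and Green's formula,
\begin{equation}\label{energy}
\tfrac18\,\mathfrak q(u)=\int_{x>|y|}\phi^2\,\frac{\eta'(\log R)^2}{R^2}+\int_{x=|y|}\eta(\log R)^2\,\phi\,\partial_\nu\phi .
\end{equation}
The slit $D$ does not contribute, since $\phi$ vanishes there. We have $\phi^2\lesssim1/r$, and $1/r$ is integrable over the unit sphere. So the first term is at most $c_1\int\eta'(t)^2dt$.

On the two walls we have $r\ge1$, and $\phi^2=\frac1{2r}+\frac y{2r^2}$ does not depend on $x$. The second term in \eqref{energy} is therefore
\[
\frac12\iint_{x>0}\eta^2\,\Bigl[\partial_y(\phi^2)\Bigr]_{y=-x}^{y=x}dx\,dz
=-\frac12\iint_{x>0}\eta^2\,\frac{x\,dx\,dz}{(x^2+z^2)^{3/2}}
=-c_2\int\eta(t)^2dt
\]
with $c_2>0$. In the last step we used that the kernel is homogeneous of degree $-2$ and that $R^2=2x^2+z^2$ on the walls.

Fix $0\ne\eta_0\in C_c^\infty(0,1)$ and put $\eta_n(t)=\eta_0(t/L-n)$ for $n\ge1$. If $L$ is large, the corresponding functions $u_n$ satisfy
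\[
\mathfrak q(u_n)\le-1,\qquad\|u_n\|^2\lesssim e^{2(n+1)L},
\]
and they have disjoint supports. By the min-max principle, $H$ has infinitely many negative eigenvalues $E_n\le-e^{-Cn}$. They converge to $0$.

It remains to remove the potential. Choose $\tau$ such that $U=W+\tau>0$, and equip $X=B\times(\R/2\pi\Z)^2$ with the metric
\[
g_B+U^{-1}ds_1^2+U\,ds_2^2 .
\]
This is a five-dimensional complete manifold with corners of codimension three. The fibers have constant area, so the Laplace--Beltrami operator acts on functions $u\,e^{\I s_1}$ as $\Delta_B+W+\tau$. It therefore has the eigenvalues $\tau_n=\tau+E_n$.

For $j>3$, apply the last construction to the line and a compactly supported potential well. This gives a manifold with cylindrical ends that has an $L^2$-eigenvalue. The product of $X$ with $j-3$ copies of it has the required properties. \qed

\appendix
\section{Admissible functions}\label{app}

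Monomials are totally ordered by their size as $\kappa\downarrow0$. It follows from the definitions that sums and continuous bilinear expressions in admissible functions are admissible. Likewise, a function holomorphic near the limit of a regular function, composed with it, is regular. The other facts that we used are collected in the next lemma; compare \cite{JMS14}. It remains true if all exponents are restricted to a subgroup of $\R$.

\begin{lem}\label{field}
An admissible function $G$ is the sum of a unique absolutely convergent series $\sum G_mm$ of monomials. If $G$ is not the zero germ, then $G=mG_1$, where $m$ is a monomial and $G_1$ is regular with nonzero limit. Consequently:
\begin{enumerate}
\item[(i)] the scalar admissible germs form a field;
\item[(ii)] if $G$ is bounded as $\kappa\downarrow0$, then it is regular;
\item[(iii)] $G$ is the zero germ if it vanishes on a sequence $\kappa_n\downarrow0$, or if $\phi G$ is the zero germ for every $\phi$ in a separating family of continuous functionals.
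\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $G=\sum_{\alpha\in\mathbb N_0^n}\Psi_\alpha m^\alpha$ is regular, where $m^\alpha=m_1^{\alpha_1}\cdots m_n^{\alpha_n}$. By Dickson's lemma every subset of $\mathbb N_0^n$ has finitely many minimal elements, and increasing $\alpha$ makes $m^\alpha$ strictly smaller. So each monomial comes from only finitely many $\alpha$, and every nonempty set of the $m^\alpha$ has a largest element.

Collect equal monomials. If the resulting coefficients do not all vanish, let $m$ be the largest monomial with $G_m\ne0$. The $\alpha$ for which $m^\alpha$ is smaller than $m$ form a finite union of sets $\alpha^{(j)}+\mathbb N_0^n$. Hence
\[
G=m\Bigl(G_m+\sum_j\frac{m^{\alpha^{(j)}}}m\,\Psi_j(m_1,\dots,m_n)\Bigr)
\]
with holomorphic functions $\Psi_j$, and the quotients in this formula are small monomials. This is the asserted factorization. Uniqueness and (i)--(iii) follow from it.
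\end{proof}

\end{document}
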